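# Two objectives are decidable, three are not: multi-objective stochastic games and cooperative synthesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a turn-based stochastic game, can the controller guarantee given lower bounds on the probabilities of several objectives at once? The decidability of this problem has been open since 2013. We settle it for every number of objectives. With three reachability objectives it is undecidable, even for one fixed stopping game. With two ω-regular objectives it is decidable in all games, even under additional almost-sure requirements, and the Pareto curve is a computable polygon. For any number of ω-regular objectives, the Pareto frontier can be approximated to any precision.

## 1. Introduction

Bloem, Ehlers and Könighofer [2] observed that a system synthesized from an assumption $\mathcal A$ and a guarantee $\mathcal G$ may satisfy $\mathcal A\to\mathcal G$ by sabotaging $\mathcal A$. They asked for systems that do as well as possible on $\mathcal A\to\mathcal G$, $\mathcal A$ and $\mathcal G$ together, and answered with a finite hierarchy of qualitative cooperation levels. Such a hierarchy cannot say how much of one property must be given up to gain some of another.

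When the environment is partly random and partly adversarial, that question becomes the basic problem of multi-objective stochastic games.

> **Achievability.** Given a finite turn-based stochastic game, objectives $\varphi_1,\dots,\varphi_k$ and $v\in\mathbb Q^k$, does the controller have a randomized, history-dependent strategy that ensures $\Pr(\varphi_i)\ge v_i$ for all $i$ against every adversary?

### Previous results

A game is *stopping* if it reaches an absorbing state almost surely under all strategies.

* Without an adversary, achievability is decidable for any number of ω-regular objectives (Etessami, Kwiatkowska, Vardi and Yannakakis [7]).
* Chen, Forejt, Kwiatkowska, Simaitis and Wiltsche [5] proved PSPACE-hardness for games, and undecidability when the controller is forbidden to randomize. They left the unrestricted problem open.
* Brenguier and Forejt [3] proved decidability for two total-reward objectives in stopping games, by showing that the Pareto curve is a polygon. They also treated determined games. Whether a frontier can have infinitely many vertices remained open.
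* The frontier can be approximated in stopping games [5, 6], and for reachability objectives in all games (Ashok, Chatterjee, Křetínský, Weininger and Winkler [1]).

Ashok et al. call decidability the main open question. They single out two open cases: stopping games with more than two objectives, and general games with two or more. Graf, Lin and Majumdar [8] still list decidability as open in 2026.

### New results

Call $v$ *strictly achievable* if $v+\varepsilon\mathbf 1$ is achievable for some $\varepsilon>0$.

**Theorem 1.** There is a fixed stopping game with three absorbing target states for which it is undecidable whether a given $v\in\mathbb Q^3$ is achievable. Membership in the closure of its achievable set is also undecidable. When the game is part of the input, strict achievability is undecidable as well.

The positive results allow an additional ω-regular requirement $\varphi_0$ that must hold with probability 1 against every adversary.

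**Theorem 2.** For every game and all ω-regular $\varphi_0,\varphi_1,\varphi_2$, the closure of the achievable set is the downward closure of a polygon. Its vertices are algebraic and computable. Achievability is decidable, including for points on the boundary.

**Theorem 3.** From a game with ω-regular $\varphi_0,\dots,\varphi_k$ one can compute a game with $k$ reachability objectives whose achievable set has the same closure. Hence the frontier can be approximated to any precision. Every strictly achievable vector is achieved by a private lottery over finitely many deterministic finite-memory strategies.

**Corollary 4 (quantitative cooperative synthesis).** Let $\mathcal A$ and $\mathcal G$ be LTL formulas over a stochastic game.

1. Among systems that satisfy $\mathcal A\to\mathcal G$ almost surely, the optimal trade-off between the guaranteed probabilities of $\mathcal A$ and $\mathcal G$ is a computable polygon. It is decidable whether a given pair of thresholds can be met.
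2. If $\mathcal A\to\mathcal G$ also carries an arbitrary threshold, the problem is undecidable, already for $\mathcal A=\mathsf G\neg p$ and $\mathcal G=\mathsf G\neg q$.

Part 1 is Theorem 2 with $\varphi_0=(\mathcal A\to\mathcal G)$. Part 2 is proved with Theorem 1.

## 2. Preliminaries

A game is a finite graph without dead ends. Each state belongs to Eve (the controller), to Adam, or to chance. A chance state $s$ moves to its successor $t$ with rational probability $p(s,t)>0$. A strategy maps histories to distributions over successors. We let Eve use private coins, which by Kuhn's theorem adds no power.

We use two kinds of payoff vector $f$.

* In a **terminal game**, some absorbing states are terminals and carry payoffs in $\mathbb Q^k$. A play that reaches no terminal pays $0$. All strategies are called *correct*.
* In an **ω-regular game**, $f_i$ is the indicator of $\varphi_i$. After a product with deterministic parity automata, every $\varphi_i$ is prefix-independent. A strategy is *correct* if it ensures $\varphi_0$ almost surely. We delete the states that have no correct strategy. Neither Adam, nor chance, nor a correct strategy moves from a remaining state to a deleted one.

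The *guarantee* of a strategy $\sigma$ from $s$ is the vector with coordinates $g(\sigma)_i=\inf_\tau \mathbb E_s^{\sigma,\tau}f_i$. Put
$$A_s=\{v\in\mathbb R^k: v\le g(\sigma)\text{ for some correct }\sigma\},\qquad h_s(w)=\sup_{v\in A_s}w\cdot v\quad(w\ge0).$$
The set $A_s$ is downward closed, and it is convex because Eve can mix strategies. Its closure $\bar A_s$ consists of the $v$ with $v-\varepsilon\mathbf 1\in A_s$ for all $\varepsilon>0$. We write ${\downarrow}$ for downward closure.

Splitting a strategy at its first move gives the equations of [5], where $t$ ranges over the successors of $s$:
$$A_s=\operatorname{conv}\bigcup_tA_t\ \ \text{(Eve)},\qquad A_s=\bigcap_tA_t\ \ \text{(Adam)},\qquad A_s=\sum_tp(s,t)A_t\ \ \text{(chance)}.\tag{1}$$
The closures satisfy the same equations. So on the simplex $\Delta$ of weights,
$$h_s=\max_th_t,\qquad h_s=\operatorname{vex}\min_th_t,\qquad h_s=\sum_tp(s,t)h_t\tag{2}$$
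in the three cases, where $\operatorname{vex}$ denotes the largest convex minorant.

**Fact 5** ([4], applied to the product with a parity automaton). For a single ω-regular objective, the values are computable, and Eve has a deterministic finite-memory strategy that is optimal after every history. In particular, she wins almost surely from states of value 1.

**Lemma 6.** Consider a terminal game with nonnegative payoffs. Let $(Y_s)$ be downward closed sets containing $0$. Suppose $Y_s$ contains the payoff of $s$ if $s$ is terminal, and the right-hand side of (1) evaluated at $Y$ otherwise. Then $\bar A_s\subseteq\bar Y_s$.

*Proof.* By induction on $n$, $Y_s$ contains every vector achievable when only terminals reached within $n$ steps are paid. Fix $\sigma$ and $i$. The expected $n$-step payoff is continuous on the compact space of Adam's strategies, and it increases with $n$ to the expected payoff. By compactness, its minimum tends to $g(\sigma)_i$. ∎

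For ω-regular games, write $\square=[0,1]^k$ and $K_s=\bar A_s\cap\square$.

**Lemma 7 (promises).** Let a correct strategy $\sigma$ achieve $v\in\square$. One can assign a *promise* in $A_t\cap\square$ to each history consistent with $\sigma$ and ending in $t$, so that:

* the first promise is $v$, and Adam's moves do not change the promise;
* at Eve's states and at chance states, the promise is the expectation of the next promise;
* against every Adam strategy, almost surely, $\varphi_i$ holds if the $i$-th coordinate of the promise stays bounded away from $0$.

In particular, the promises form a martingale.

*Proof.* Let $\sigma_\rho$ be the residual strategy after history $\rho$. It is correct. We maintain $v(\rho)\le g(\sigma_\rho)$. Adam's moves preserve this inequality. For the other moves put
$$v(\rho t)_i=g(\sigma_{\rho t})_i\,v(\rho)_i/g(\sigma_\rho)_i,$$
with $0/0=0$. The conditional probability of $\varphi_i$ after $\rho$ is at least $v(\rho)_i$, so Lévy's zero–one law gives the last item. ∎

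The same rescaling shows that the chance equation in (1) holds for the sets $A_s\cap\square$ and for the sets $K_s$.

## 3. Three objectives are undecidable

Think of a weight vector $w$ as Eve's belief about which objective Adam is attacking, as in Aumann and Maschler's games with incomplete information. With three objectives, a gadget can apply an affine map to a number stored in $w$. One part of our game uses this to write words into $w$. Another part forces Eve to spell the stored word to a probabilistic automaton, even though she sees its state.

In this section, games are terminal games with payoffs in $\mathbb Q^3$.

### 3.1 The undecidable problem

We use probabilistic automata over the alphabet $\{-1,+1\}$. They have rational transition matrices $M_a$, a rational initial distribution, and rational outputs $o(q)\in[-\frac12,\frac12]$. They also have an absorbing state $\bot$ with $o(\bot)=0$. Let $\mathrm{out}_q(u)$ be the expected output after reading $u$ from $q$, and let $\mathrm{out}(u)$ be the same quantity from the initial distribution.

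The next lemma combines standard encodings.

**Lemma 8.** There is a fixed such automaton for which it is undecidable, given $u$, whether $\mathrm{out}(u'u)<0$ for some word $u'$.

*Proof.* By the Davis–Putnam–Robinson–Matiyasevich theorem [10], there is an integer polynomial $Q$ such that solvability of $Q(n_1,\dots,n_j,n)=0$ in natural numbers, given $n$, is undecidable. Call the letters $\mathtt b,\mathtt c$. Put
$$F(\mathtt c^{n_1}\mathtt b\cdots\mathtt c^{n_j}\mathtt b\,\mathtt c^n)=Q(n_1,\dots,n_j,n)^2-1,$$
and $F=0$ on words of any other form.

Integer-weighted automata compute the indicator of this form and each block length. They are closed under linear combinations and pointwise products. Hence $F(a_1\cdots a_m)=\iota^{\mathsf T}N_{a_1}\cdots N_{a_m}\eta$ for some integer matrices and vectors.

Following Turakainen [13], take two states $q^+,q^-$ for each index $q$, together with $\bot$. Let $\kappa>0$ be a small rational. On letter $a$, move from a copy of $q$ to a copy of $q'$ with probability $\kappa|N_a(q,q')|$, changing sign if the entry is negative. Start in $q^{\operatorname{sign}\iota_q}$ with probability $\kappa|\iota_q|$. Send all remaining probability to $\bot$, and put $o(q^\pm)=\pm\kappa\eta_q$.

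Then $\mathrm{out}(u)=\kappa^{|u|+2}F(u)$ for every word $u$. The input $\mathtt b\mathtt c^n$ now encodes solvability for $n$. ∎

### 3.2 The substitution gadget

Put $\lambda=1/100$ and
$$W(x)=(1,\ 5+x,\ 5-x),\qquad H_s(x)=h_s(W(x))\quad(|x|\le5).$$
For an affine function $\ell$ of $x$, put
$$[\ell]=\big(0,\ \ell(5)/10,\ \ell(-5)/10\big),\qquad \|\ell\|=\max_{|x|\le5}|\ell(x)|.$$
Thus $[\ell]$ is the unique vector with first coordinate $0$ and $W(x)\cdot[\ell]\equiv\ell(x)$. Also, $[\ell]\le[\ell']$ if and only if $\ell\le\ell'$ on $[-5,5]$.

**Lemma 9.** Let $\psi$ be a nonconstant rational affine map with $\psi([-1,1])\subseteq[-5,5]$. There is an acyclic gadget with entry $s$ and exit $t$ that ends the play with probability at least $1/2$ and has the following properties in every game containing it.

(a) $H_s(x)\le2\lambda\min\{100,\ H_t(\psi(x))\}$ for $|x|\le1$.

(b) If $\|\ell\|\le100$ and $t$ is treated as a terminal with payoff $[\ell]$, then Eve achieves $[2\lambda\,\ell\circ\psi]$ from $s$. In particular, for such $\ell$, $[\ell]\in A_t$ implies $[2\lambda\,\ell\circ\psi]\in A_s$.

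*Proof.* Let $W'(x)=16\lambda W(\psi(x))$. On $[-1,1]$ we have $0\le W'\le W$. Let $W^i$ take its first $i$ coordinates from $W'$ and the others from $W$, so that $W^0=W$ and $W^3=W'$.

For $i=1,2,3$, the two coordinates of $W^i$ other than the $i$-th are, respectively,
$$\{5+x,\ 5-x\},\qquad\{16\lambda,\ 5-x\},\qquad\{16\lambda,\ 16\lambda(5+\psi(x))\}.$$
Each pair is a basis of the affine functions. So there is $n^i\in\mathbb Q^3$ with $n^i_i=1$ and $W^i(x)\cdot n^i\equiv0$.

Let $L$ be a large integer. The gadget has Adam states $s=s_0,s_1,s_2,s_3$. At $s_{i-1}$, for $i=1,2,3$, Adam has two options.

* He ends the play, with payoff $0$ in coordinate $i$ and $L$ in the other two.
* He has a fair coin tossed. On heads the play moves to $s_i$. On tails Eve chooses between the terminal payoffs $Ln^i$ and $-Ln^i$.

At $s_3$, Adam chooses between the terminal payoff $[100]$ and the exit $t$.

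(a) Let $v\in A_{s_{i-1}}$. By (1), $v_i\le0$, and $v\le\frac12(v'+\mu n^i)$ for some $v'\in A_{s_i}$ and some real $\mu$. The vector $W^i(x)$ arises from $W^{i-1}(x)$ by lowering coordinate $i$. Hence
$$W^{i-1}(x)\cdot v\ \le\ W^i(x)\cdot v\ \le\ \tfrac12W^i(x)\cdot v'.$$
Three such steps give $H_s(x)\le\frac18h_{s_3}(W'(x))=2\lambda H_{s_3}(\psi(x))$, which implies (a).

(b) Put $v^3=[\ell]$ and $v^{i-1}=\frac12(v^i-v^i_i\,n^i)$. Choose $L$ to bound the absolute values of all coordinates of these vectors, uniformly over $\|\ell\|\le100$.

Since $[\ell]\le[100]$, the vector $v^3$ is achievable from $s_3$. Suppose $v^i$ is achievable from $s_i$. On tails, Eve randomizes so that her mean payoff is $-v^i_in^i$. This gives $v^{i-1}$ under Adam's second option. His first option also pays at least $v^{i-1}$, because $v^{i-1}_i=0$. So $v^0$ is achievable from $s$.

Again because $v^{i-1}_i=0$, we have the identities
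$$W^{i-1}\cdot v^{i-1}=W^i\cdot v^{i-1}=\tfrac12W^i\cdot v^i.$$
Thus $W\cdot v^0=2\lambda\,\ell\circ\psi$. As $v^0_1=0$, this says $v^0=[2\lambda\,\ell\circ\psi]$. ∎

### 3.3 Reading a word

For $a=\pm1$ let $\psi_a(x)=3x-2a$. Define numbers $x_u\in[-1,1]$ and affine functions $m_u$, starting from the empty word $\epsilon$:
$$x_\epsilon=0,\quad x_{au}=\psi_a^{-1}(x_u),\qquad m_\epsilon=\tfrac32,\quad m_{au}(x)=10ax+\lambda\,m_u(\psi_a(x)).$$
Note that $ax_{au}\ge\frac13$ and $\|\ell\circ\psi_a\|\le4\|\ell\|$. By induction, for $|c|\le\frac12$,
$$\|m_u+\lambda^{|u|}c\|\le100,\qquad m_u(x_u)+\lambda^{|u|}c\ge1.\tag{3}$$

For each automaton state $q$, create an Eve state $R_q$. There she either stops with payoff $[\frac32+o(q)]$ or chooses a letter $a$. After she chooses $a$, a fair coin is tossed. On tails the play ends with payoff $[20ax]$. On heads it enters a gadget for $\psi_a$, whose exit is a chance state moving to $R_{q'}$ with probability $M_a(q,q')$.

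**Lemma 10.** For all $q$ and $u$, the function $\ell=m_u+\lambda^{|u|}\mathrm{out}_q(u)$ satisfies $[\ell]\in A_{R_q}$ and $H_{R_q}(x_u)=\ell(x_u)$.

*Proof.* We use induction on the word. For membership, Eve stops if the word is empty. For a word $au$ she chooses $a$. By induction and (1), she achieves $[m_u+\lambda^{|u|}\mathrm{out}_q(au)]$ from the exit of the gadget. Lemma 9(b) applies by (3) and gives the claim.

Membership gives the lower bound on $H_{R_q}$. For the upper bound, Lemma 9(a) shows that at $|x|\le1$ the letter $a$ is worth at most
$$10ax+\lambda\min\Big\{100,\ \sum_{q'}M_a(q,q')H_{R_{q'}}(\psi_a(x))\Big\}.$$
At $x_\epsilon=0$ this is at most $1\le\frac32+o(q)$, so stopping is optimal.

At $x_{au}$, the letter $a$ is worth at most $\ell(x_{au})$ by induction, where $\ell$ is the function for $au$. By (3), $\ell(x_{au})\ge\frac{10}3$. Stopping is worth at most $2$, and the letter $-a$ at most $-\frac{10}3+1$. ∎

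Add a state $D$ with two successors: $R_\bot$, and a chance state that picks $R_q$ according to the initial distribution. Put
$$c_u=\begin{cases}\lambda^{|u|}\min\{\mathrm{out}(u),0\}&\text{if Adam owns }D,\\ \lambda^{|u|}\max\{\mathrm{out}(u),0\}&\text{if Eve owns }D.\end{cases}$$
The vectors that Lemma 10 supplies for the two successors are comparable, since their affine functions differ by a constant. So in both cases
$$[m_u+c_u]\in A_D,\qquad H_D(x_u)=m_u(x_u)+c_u.\tag{4}$$

### 3.4 Generating all words

Add a chance state $Z$. With probability $\frac12$ it moves to $D$. For each $a$, with probability $\frac14$ it enters a gadget for $\psi_a^{-1}$ whose exit is $Z$. Every cycle outside the terminals passes through a gadget, so the game is stopping.

Define the constants
$$\alpha=\frac1{2(1-\lambda^2)},\qquad\gamma=\frac{20\lambda\alpha}{3(1-\lambda)},\qquad e_u=\frac12\sum_{u'}\Big(\frac\lambda2\Big)^{|u'|}c_{u'u},$$
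and the affine functions $y_u=\alpha m_u+\gamma+e_u$. By (3), $\|y_u\|\le100$.

**Lemma 11.** For all $u$, $[y_u]\in A_Z$ and $H_Z(x_u)=y_u(x_u)$.

*Proof.* We have $\sum_am_{au}\circ\psi_a^{-1}=\frac{40}3+2\lambda m_u$ and $e_u=\frac12c_u+\frac\lambda2\sum_ae_{au}$. By the choice of $\alpha$ and $\gamma$, these give
$$y_u=\tfrac12(m_u+c_u)+\tfrac\lambda2\sum_ay_{au}\circ\psi_a^{-1}.\tag{5}$$

Eve keeps a word $u$ in memory. If the play moves to $D$, she plays for $[m_u+c_u]$. If it enters the gadget for $\psi_a^{-1}$, she plays as in Lemma 9(b) with $\ell=y_{au}$. On returning to $Z$ she replaces $u$ by $au$.

Cut the play at the $n$-th return to $Z$, and pay $[y_{\tilde u}]$ there, where $\tilde u$ is the current word. By (5) and induction on $n$, Eve guarantees $[y_u]$ in the cut game. The cut occurs with probability at most $2^{-n}$, and all payoffs are bounded. Hence $[y_u]\in A_Z$.

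Conversely, Lemma 9(a) gives
$$H_Z(x_u)\le\tfrac12H_D(x_u)+\tfrac\lambda2\sum_aH_Z(x_{au}).$$
By (4) and (5), the finite number $d=\sup_u(H_Z(x_u)-y_u(x_u))$ satisfies $d\le\lambda d$. So $d\le0$. ∎

### 3.5 Proof of Theorem 1 and Corollary 4(2)

Take the automaton of Lemma 8 and give $D$ to Adam. This fixes the game. Given $u$, compute the rational vector $v=[\alpha m_u+\gamma]$.

* If $\mathrm{out}(u'u)\ge0$ for all $u'$, then $e_u=0$, so $v\in A_Z$.
* Otherwise $e_u<0$. Then $W(x_u)\cdot v>H_Z(x_u)$, so $v\notin\bar A_Z$.

Thus membership in $A_Z$ and membership in $\bar A_Z$ are both undecidable.

For strict achievability, negate all outputs and give $D$ to Eve. It is then undecidable whether $e_u>0$. Add an initial fair coin toss. Heads leads to $Z$. On tails Eve chooses as payoff a vertex of the polygon
$$\{n:W(x_u)\cdot n=0,\ \|n\|_\infty\le20\}.$$
Write $\beta=y_u(x_u)$. Since $W(x_u)\cdot\mathbf 1=11$, the polygon contains $\frac\beta{11}\mathbf 1-[y_u]$. So $\frac\beta{22}\mathbf 1$ is achievable. No larger multiple of $\mathbf 1$ is achievable, since the weight $W(x_u)$ has value $\beta/2$. Hence the rational vector $\frac1{22}(\alpha m_u(x_u)+\gamma)\mathbf 1$ is strictly achievable exactly when $e_u>0$.

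It remains to turn payoffs into probabilities. Take four sinks with affinely independent payoff vectors, whose barycentre is $r$. For a small rational $\delta>0$, replace each terminal payoff $v$ by the lottery over these sinks with mean $r+\delta v$. The game is stopping, so $A_s$ becomes $r+\delta A_s$.

For Theorem 1, use the zero vector and the three unit vectors. For Corollary 4(2), let the sinks carry the four valuations of $p,q$, and make both propositions false elsewhere. The truth values of $(\mathcal A\to\mathcal G,\mathcal A,\mathcal G)$ are then $(1,0,0)$, $(0,1,0)$, $(1,0,1)$ and $(1,1,1)$. These are affinely independent. ∎

**Remark.** The lines $m_u$ support $H_{R_\bot}$ at the distinct points $x_u$. Their slopes $10\sum_ia_i(3\lambda)^{i-1}$, for $u=a_1\cdots a_n$, are also distinct. So $H_{R_\bot}$ is not piecewise affine, and a three-objective frontier can have infinitely many vertices. This answers the question raised in [3].

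## 4. From ω-regular objectives to reachability

Fix an ω-regular game. Let $I\subseteq\{1,\dots,k\}$ and let $X$ be a set of states. Call $(I,X)$ an **offer at $s$** if from $s$ Eve can ensure almost surely
$$\text{“the play visits }X\text{”}\quad\text{or}\quad\varphi_0\wedge\bigwedge_{i\in I}\varphi_i.\tag{6}$$
Offers are computable by Fact 5. They play the role that accepting end components play in [7].

Build a terminal game $\hat\Gamma$ as follows. For each state $s$, add an Eve state $\hat s$ and redirect all edges into $s$ to $\hat s$. From $\hat s$, Eve either moves to $s$ or makes an offer $(I,X)$ at $s$. After an offer, Adam either ends the play with the indicator vector $\mathbf 1_I$ as payoff, or moves to $\hat t$ for some $t\in X$.

All payoffs lie in $\{0,1\}^k$, so $\hat\Gamma$ has $k$ reachability objectives. Let $B_s$ be the closure of its achievable set at $\hat s$, and let $b_s$ be the support function of $B_s$. By (1), every offer $(I,X)$ at $s$ gives
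$$B_s\supseteq{\downarrow}\mathbf 1_I\cap\bigcap_{t\in X}B_t.\tag{7}$$

Let $F_s\subseteq A_s$ be the set of vectors achieved in the original game by finite private lotteries over correct deterministic finite-memory strategies.

**Proposition 12.** $B_s=\bar F_s=\bar A_s$.

*Proof that $B_s\subseteq\bar F_s$.* The sets $F_s$ are convex and contain $0$. Each contains the right-hand side of (1) evaluated at $F$. They also satisfy (7) with $F$ in place of $B$. To see this, Eve plays a finite-memory strategy for (6), and on reaching $t\in X$ she switches to a strategy drawn from her lottery for $t$.

Now apply Lemma 6 to $\hat\Gamma$. Assign $F_s$ to both $s$ and $\hat s$, assign ${\downarrow}\mathbf 1_I\cap\bigcap_{t\in X}F_t$ to the offer $(I,X)$, and assign ${\downarrow}\mathbf 1_I$ to its terminal.

*Proof that $\bar A_s\subseteq B_s$.* Let $d$ be the maximum of $w\cdot z-b_s(w)$ over all triples $(s,z,w)$ with $z\in K_s$ and $w\in\Delta$. We must show $d\le0$, so suppose $d>0$.

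Call a triple *critical* if it attains $d$. Fix $z,w$ from a critical triple with the largest $|z|^2+|w|^2$, in the Euclidean norm. Put
$$M=\{s:(s,z,w)\text{ is critical}\},\qquad X=\{t\notin M:z\in K_t\},\qquad I=\{i:z_i>0\}.$$

*Step 1: $z$ is an extreme point of $C=\operatorname{conv}\bigcup_{s\in M}K_s$.* Let $s\in M$ and $v\in K_s$. Then $w\cdot v\le w\cdot z$. If equality holds, $(s,v,w)$ is critical, so $|v|\le|z|$. Thus $z$ has maximal norm in a face of $C$, and is therefore extreme.

*Step 2: chance cannot leave $M$.* Let $s\in M$ be a chance state. Write $z=\sum_tp(s,t)z_t$ with $z_t\in K_t$. Since $b_s\ge\sum_tp(s,t)b_t$,
$$d\le\sum_tp(s,t)\big(w\cdot z_t-b_t(w)\big).$$
So every $(t,z_t,w)$ is critical, and $|z_t|\le|z|$. Strict convexity gives $z_t=z$, hence $t\in M$.

*Step 3: $(I,X)$ is an offer at every $s\in M$.* Take $\delta>0$ smaller than $z_i$ for all $i\in I$, and smaller than the distance from $z$ to each $K_t$ that does not contain $z$.

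Let Eve play for a vector $v\in A_s\cap\square$ close to $z$, and fix a strategy of Adam. Stop the promise martingale when the state leaves $M$ or the promise is more than $\delta$ from $z$. The stopped martingale stays in $C$, including at its last step. Indeed, Adam's moves keep the promise, Eve's moves from $s'$ to $t$ have $K_t\subseteq K_{s'}$, and chance stays in $M$. So its limit $V$ takes values in $C$ and has mean $v$.

The only probability measure on $C$ with barycentre at the extreme point $z$ is the point mass. By weak compactness, $\Pr(|V-z|>\delta)\le\delta$ once $v$ is close enough to $z$, whatever Adam does.

Suppose $|V-z|\le\delta$. If the process stopped, it did so at some $t\notin M$ with $V\in K_t$. Then $z\in K_t$, so $t\in X$. If it never stopped, Lemma 7 and correctness give $\varphi_0\wedge\bigwedge_{i\in I}\varphi_i$ almost surely. So (6) has value at least $1-\delta$. As $\delta$ is arbitrarily small, Fact 5 completes the step.

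*Step 4: the contradiction.* Put $y=z-d\mathbf 1$ and fix $s\in M$. By the definition of $d$, we have $y\in B_t$ whenever $z\in K_t$. Also $w\cdot y=b_s(w)$. By (7), $y$ maximizes $w$ over ${\downarrow}\mathbf 1_I\cap\bigcap_{t\in X}B_t$. Since $y$ is interior to ${\downarrow}\mathbf 1_I$, it maximizes $w$ over $\bigcap_{t\in X}B_t$. In particular $X\ne\emptyset$.

The convex sets $B_t$ have a common interior point. So the normal cone of their intersection at $y$ is the sum of their normal cones [11, Cor. 23.8.1]. Normals to downward closed sets are nonnegative. Therefore $w$ is a convex combination, with positive coefficients, of some vectors $w_t\in\Delta$ with $t\in X$ and $w_t\cdot y=b_t(w_t)$.

Each such $(t,z,w_t)$ is critical, so $|w_t|\le|w|$. Strict convexity gives $w_t=w$. Then $t\in M$, contradicting $t\in X$. ∎

**Proof of Theorem 3.** The required game is $\hat\Gamma$. For any game with reachability objectives and any $\varepsilon>0$, the main theorem of [1] computes inner and outer approximations of the achievable set that differ by less than $\varepsilon$ along every nonnegative ray from the origin. Apply it to $\hat\Gamma$. Finally, $v+\varepsilon\mathbf 1\in A_s\subseteq\bar F_s$ implies $v\in F_s$. ∎

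## 5. Two objectives: computing the polygon

By Proposition 12, it suffices to treat a terminal game with payoffs in $[0,1]^2$. Write $h_s(\theta)$ for $h_s((\theta,1-\theta))$. These functions on $[0,1]$ are convex, nonnegative and Lipschitz.

We use two standard facts about the convex envelope of a continuous function on an interval. It is affine on any open interval where it is strictly below the function. Each point of its graph is a convex combination of points on the graph of the function.

We also use the following bound. Fix a strategy $\sigma$ and a set $T$ of states containing all terminals. Let Adam follow some fixed strategy until the play reaches $T$, and let $s_T$ be the state reached. Then
$$\theta g(\sigma)_1+(1-\theta)g(\sigma)_2\ \le\ \mathbb E\big[\mathbf 1_{\{T\text{ is reached}\}}\,h_{s_T}(\theta)\big].\tag{8}$$
To see this, let Adam continue from $T$ with an almost optimal reply for coordinate $1$, or with one for coordinate $2$, and average the two resulting bounds. Plays that avoid $T$ pay $0$.

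**Lemma 13.** Each $h_s$ is piecewise affine with finitely many pieces.

*Proof.* Fix $\theta_0<1$, and let $\ell_s\le h_s$ be the right tangent of $h_s$ at $\theta_0$. By (2), the following hold on a small enough interval $J=(\theta_0,\theta_0+\delta)$.

* Every $\ell_s$ is nonnegative.
* At Eve's states, $\ell_s\ge\ell_t$ for all successors $t$.
* At chance states, $\ell_s=\sum_tp(s,t)\ell_t$.
* At Adam's states, either some successor has $\ell_t=\ell_s$, or $h_s<\min_th_t$ on $J$. In the second case $h_s$ is affine on $J$, so $h_s=\ell_s$ there.

Let $T$ be the set of states with $h_s=\ell_s$ on $J$. It contains all terminals. Outside $T$, let Adam move to a successor with the same tangent. For $\theta\in J$ and any $\sigma$, the process $\ell_{s_n}(\theta)$ along the play, stopped at $T$, is a nonnegative supermartingale. So (8) gives $h_s(\theta)\le\ell_s(\theta)$ for every $s$.

Thus all $h_s$ are affine just to the right of $\theta_0$. The same argument works on the left, and compactness of $[0,1]$ finishes the proof. ∎

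To compute $h$, we must distinguish it from other solutions of (2). We use a variant of the deflation idea of [9, 1].

A *solution* is a family $h'$ of continuous, convex, nonnegative functions that satisfies (2) and agrees with $h$ at terminals. A *trap* for $h'$ consists of $\theta\in[0,1]$, $c>0$ and a nonempty set $M$ of nonterminal states such that:

* $h'_s(\theta)=c$ for all $s\in M$;
* chance states in $M$ have all their successors in $M$;
* Adam's states in $M$ have some successor in $M$;
* each successor $t\notin M$ of an Eve state in $M$ has $h'_t(\theta)<c$.

**Lemma 14.** The family $h$ is the only solution without a trap.

*Proof.* If $h$ had a trap, Adam could stay in $M$ until Eve leaves it. Applying (8) with $T$ the complement of $M$ would give $h_s(\theta)<c$ on $M$, a contradiction.

Let $h'\ne h$ be a solution. Lemma 6, applied to the sets with support functions $h'_s$, gives $h'\ge h$. Let $d>0$ be the maximum of $h'_s(\theta)-h_s(\theta)$, and take the largest $\theta$ at which it is attained. Let $M_0$ be the set of states attaining it at $\theta$. Let $c\ge d$ be the largest value of $h'_s(\theta)$ on $M_0$, and let $M\subseteq M_0$ be the states with this value. We check that this is a trap. No terminal lies in $M_0$. Let $s\in M$.

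If $s$ is a chance state, averaging shows first that all its successors lie in $M_0$, and then that they lie in $M$.

If $s$ belongs to Eve, each successor has $h'_t(\theta)\le c$ and $h_t(\theta)\le c-d$. So $h'_t(\theta)=c$ implies $t\in M$.

If $s$ belongs to Adam, write $(\theta,h_s(\theta))=\sum_j\mu_j(\theta_j,h_{t_j}(\theta_j))$ as a convex combination, with successors $t_j$ and all $\mu_j>0$. Then
$$c\le\sum_j\mu_jh'_{t_j}(\theta_j)\le h_s(\theta)+d=c.$$
So every $(t_j,\theta_j)$ attains $d$. Maximality of $\theta$ forces $\theta_j=\theta$. Thus $t_j\in M_0$ and $h'_{t_j}(\theta)\ge c$, which gives $t_j\in M$. ∎

For each $N$, consider the statement that a trap-free solution exists in which every function is a maximum of $N$ affine functions. It is a first-order sentence over the reals. By Tarski's theorem [12] we can decide it and, if it is true, compute algebraic witnesses. Try $N=1,2,\dots$. The search ends by Lemma 13, and it returns $h$ by Lemma 14. This computes the polygons of Theorem 2.

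## 6. Two objectives: deciding the boundary

The achievable set need not be closed. Consider a cycle of four states, owned alternately by Eve and Adam. Eve may stop with $(1,0)$ at her first state and with $(0,1)$ at her second. Adam may stop with $(\frac12,\frac12)$ at either of his.

By stopping with a small probability at each visit, Eve comes arbitrarily close to $(\frac12,\frac12)$. She cannot achieve it. If she never stops, Adam cycles forever. Otherwise he stops just after her first positive stopping probability, which leaves the payoff unbalanced.

We therefore need an additional argument. Return to the original ω-regular game with $k=2$, whose polygons $\bar A_s$ are now known. Put $O_s=\square\cap\operatorname{int}\bar A_s\subseteq A_s$.

Let $Y=(Y_s)$ be a family of subsets of $\square$. Call a pair $(t,v)$ **free** for $Y$ if one of the following holds.

1. $v\in O_t$.
2. $v$ lies strictly between two distinct points of $Y_t$.
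3. The state $t$ belongs to Eve or chance, and $v=\sum_{t'}q(t')v_{t'}$. Here $q$ is a distribution on the successors of $t$, equal to $p(t,\cdot)$ in the chance case. On the support of $q$, the points $v_{t'}$ lie in $Y_{t'}$ and are not all equal to $v$.

A **certificate** is a family of possibly empty or degenerate convex polygons $P_s\subseteq\square$ with the following property. Put $Y_s=P_s\cup O_s$. For every $s$ and every vertex $v$ of $P_s$, the pair
$$\big(\{i:v_i>0\},\ \{t:(t,v)\text{ is free for }Y\}\big)\tag{9}$$
is an offer at $s$.

Let $n_t$ be the number of edges of $\bar A_t$, including its two unbounded edges.

**Proposition 15.** A vector $v\in\square$ lies in $A_s$ if and only if $v\in P_s\cup O_s$ for some certificate in which each $P_t$ has at most $2n_t$ vertices.

The offers form a computable finite table. So this condition is first-order over the reals with algebraic parameters, and Proposition 15 completes the proof of Theorem 2.

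### Certificates are sound

Eve keeps a promise, initially $v$, and plays in rounds. A round starts at a state $s$ with a promise in $Y_s$.

If the promise is in $O_s$, she switches permanently to a correct strategy achieving it. Otherwise she privately replaces it by a random vertex of $P_s$ with the same mean. She keeps this vertex as her promise and follows the strategy for the offer (9), until the current state and promise form a free pair.

If the pair is free by item 1, she switches permanently as above. Otherwise she performs a fixed randomization witnessing item 2 or item 3, and starts a new round.

The promises form a bounded martingale. There are finitely many pairs of a state and a vertex, so the conditional variances of the fixed randomizations have a positive lower bound. A bounded martingale has finite expected total variance. Hence there are almost surely finitely many rounds.

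In the last round, either Eve switches to a correct strategy achieving her promise, or she follows an offer strategy forever. In the second case, almost surely $\varphi_0$ holds, and so does every objective with a positive promise. So the strategy is correct, and $\Pr(\varphi_i)$ is at least the expected final promise in coordinate $i$, which is $v_i$. ∎

### Certificates are complete

**Points on the axes are attained.** Let $z\in K_s$ with, say, $z_1=0$. Then $z_2$ is at most the value of $\varphi_0\wedge\varphi_2$ at $s$. Let Eve follow the strategy of Fact 5 for this objective until a state of value $0$ occurs, and then follow any correct strategy.

Until the switch, the value is a submartingale. So with probability at least $z_2$ the switch never happens. On that event the value stays bounded away from $0$, and $\varphi_0\wedge\varphi_2$ holds almost surely by Lévy's law. The strategy is therefore correct, and $z\in A_s$.

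**The certificate.** For each edge $E$ of $\bar A_t$, the set $E\cap A_t\cap\square$ is an interval, possibly empty or a single point. For small $\varepsilon>0$, make it closed by moving each missing endpoint inward by distance $\varepsilon$. Let $P^\varepsilon_t$ be the convex hull of these closed intervals, and put $Y^\varepsilon_t=P^\varepsilon_t\cup O_t$.

Then $P^\varepsilon_t$ has at most $2n_t$ vertices. Every fixed point of $A_t\cap\square$ lies in $Y_t^\varepsilon$ for all small $\varepsilon$. There are finitely many endpoints, so it suffices to verify (9) for each of them for all small $\varepsilon$.

**Case 1: an endpoint $z\in A_s$.** Let $X$ be the set of $t$ such that $(t,z)$ is free for the family $(A_{t'}\cap\square)_{t'}$. For small $\varepsilon$, all these pairs are free for $Y^\varepsilon$. Follow a correct strategy achieving $z$. Its promise cannot change before $X$ is visited, by item 3. Lemma 7 shows that $(\{i:z_i>0\},X)$ is an offer at $s$.

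**Case 2: a moved endpoint $z+\varepsilon e$,** where $z\in K_s\setminus A_s$ and $e$ is a unit vector. Both coordinates of $z$ are positive, because points on the axes are attained.

Choose $r>0$ so small that the segment $L=\{z+xe:0<x\le r\}$ lies in $A_s\cap\square$ and has positive distance from the axes. By convexity, we may also assume that each $A_t$ either contains $L$ or misses it. Put
$$R=\{t:L\subseteq A_t\},\qquad X=\{t\in R:(t,z+\varepsilon e)\text{ is free for }Y^\varepsilon\text{ for all small }\varepsilon\}.$$

Let $t\in R\setminus X$. Then $z\notin A_t$, since otherwise item 2 would put $t$ in $X$. Also $L$ misses $O_t$, since otherwise convexity and item 1 would put $t$ in $X$. So $L$ lies on an edge of $\bar A_t$. Let $w$ be its outer normal, and for each state $t'$ put
$$J_{t'}=\{v\in A_{t'}\cap\square:w\cdot v=h_{t'}(w)\}.$$
The interval $J_t$ starts at $z$, excludes $z$, and has direction $e$.

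*Claim.* Suppose a promise of Lemma 7 at $t\in R\setminus X$ lies in $L$. Then the next promise is $z+x'e$ with $x'\ge0$, and either $x'>r$ or the next state is in $R$.

If Adam owns $t$, the promise does not change, and the claim follows.

If Eve owns $t$, the next promises lie in $A_t\cap\square$ and average to a point of the edge. So they lie in $J_t$, and the claim follows.

If $t$ is a chance state, the next promises lie in the intervals $J_{t'}$, and $J_t=\sum_{t'}p(t,t')J_{t'}$. Let $z_{t'}$ be the first endpoint of $J_{t'}$ in direction $e$. Then $\sum_{t'}p(t,t')z_{t'}=z$.

Let $\pi>0$ be the total probability of the successors for which $J_{t'}$ is not a single point. Give these successors the points $z_{t'}+(\varepsilon/\pi)e$, and give the others $z_{t'}$. For small $\varepsilon$, these points lie in $Y^\varepsilon_{t'}$ and average to $z+\varepsilon e$.

If $\pi<1$ or some $z_{t'}\ne z$, these points witness item 3 for all small $\varepsilon$, contradicting $t\notin X$. So every $J_{t'}$ is a nondegenerate interval starting at $z$. Hence $t'\in R$ and $x'\ge0$, which proves the claim.

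Now play from $s$ for $z+xe$, with $0<x<r$, and write the promises as $z+x_ne$. Stop when the play visits $X$ or $x_n>r$. Before stopping, the state $t$ is in $R\setminus X$ by the claim, and the promise is in $L$ because $z\notin A_t$.

The stopped process $x_n$ is a nonnegative martingale, so it exceeds $r$ with probability at most $x/r$. If it is never stopped, $\varphi_0\wedge\varphi_1\wedge\varphi_2$ holds almost surely by Lemma 7 and correctness. Letting $x\to0$ and using Fact 5, we find that $(\{1,2\},X)$ is an offer at $s$. This gives (9) for all small $\varepsilon$, and proves Proposition 15 and Theorem 2. ∎

The proof gives no explicit bound on the number of vertices of the polygon. The complexity of the two-objective problem remains open.
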